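# Twists along twins and negatively curved metrics on hyperbolic 5-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A twist along a pair of unknotted 2-spheres in a 4-manifold can be read off from a loop of circles in the manifold obtained by surgering either sphere, and that loop extends the twist over a 5-dimensional product cobordism. We use such twists of $S^1\times S^3$ to reglue the tube around a closed geodesic. We show that every closed hyperbolic 5-manifold has finite covers whose moduli spaces of negatively curved metrics have arbitrarily many components, each of which contains an almost hyperbolic metric. Farrell and Ontaneda had found disconnected moduli spaces in dimensions ten and higher.

## 1 Introduction

By the moduli space of negatively curved metrics on a closed manifold $M$ we mean
$$\mathcal M^{<0}(M)=\mathrm{Met}^{<0}(M)/(\mathbb R_+\times \mathrm{Diff}(M)),$$
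where $\mathrm{Met}^{<0}(M)$ is the space of metrics of negative sectional curvature with the smooth topology. If $M$ is hyperbolic of dimension $n\geq3$, Mostow rigidity says that the hyperbolic metrics form one point of this space. It is disconnected exactly when some negatively curved metric cannot be deformed to a hyperbolic one. To look for such a metric, one can cut out a wide tube around a closed geodesic and glue it back by a diffeomorphism $f$ of $S^1\times S^{n-2}$. If $f$ is pseudoisotopic to the identity, the manifold does not change. If $f$ is not isotopic to a linear map, even through homeomorphisms, the geodesics leaving the core may remember it.

Burns and Katok [2, Question 7.1] asked whether $\mathrm{Met}^{<0}(M)$ is connected. For $n\geq 10$, Farrell and Ontaneda showed that it is not [7]. They then used the construction above to find disconnected Teichmüller spaces [8] and, on covers of non-arithmetic hyperbolic manifolds, disconnected moduli spaces [9], again for $n\geq10$. Their gluing maps are detected by 2-torsion in stable pseudoisotopy theory. When $n=5$ the gluing takes place along a 4-manifold, and to our knowledge the Teichmüller and moduli questions have remained open.

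Our gluing maps are related to the work of Gay and Hartman [10, 12], whose construction we use in Lemma 4. They study a twist along a Montesinos twin by surgering one of its two spheres. This turns the twist into a loop of attaching circles for a 5-dimensional 2-handle, and either sphere may be used. The twists we need are most conveniently written in the barbell form of Budney and Gabai [3].

**Definition 1.** In $[-2,2]^4$ consider the arcs $c_R=\{(0,s,0,0)\}$ and $c_S=\{(s,0,1,0)\}$. Translate the middle part of $c_S$ in the last two coordinates, so that its midpoint goes once around the unit circle. Carry a thin tube around $c_S$ along with it. Extend this loop to an ambient isotopy that is fixed near the boundary and near $c_R$. The end of the isotopy restricts to a diffeomorphism $\tau$ of the *barbell*
$$\mathcal B=[-2,2]^4\setminus(\nu c_R\cup \nu c_S)\cong (S^2\times D^2)\,\natural\,(S^2\times D^2),$$
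equal to the identity near $\partial\mathcal B$. The barbell is a regular neighborhood of the meridian spheres $R,S$ of the two arcs together with an arc joining them, the *bar*. The *twist* along a barbell embedded in a 4-manifold is the extension of $\tau$ by the identity.

A finger move along the bar makes $R\cup S$ a Montesinos twin. See [11, 13] for the comparison between the two kinds of twist. We will only use the description by loops.

Our main result is this.

**Theorem 2.** *Let $M_0$ be a closed hyperbolic 5-manifold, let $N\geq1$ and let $\epsilon>0$. Then $M_0$ has a finite cover $M$ carrying metrics $g_1,\dots,g_N$ with sectional curvatures in $[-1-\epsilon,-1+\epsilon]$ such that $g_1,\dots,g_N$ and the hyperbolic metric lie in $N+1$ different components of $\mathcal M^{<0}(M)$.*

In particular, the Teichmüller space of negatively curved metrics on $M$ is disconnected. Also, no flow, such as the normalized Ricci flow, can take $g_j$ smoothly to a hyperbolic metric while keeping the curvature negative. No hypothesis of non-arithmeticity is needed.

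The construction gives nothing in dimension four, because every diffeomorphism of $S^1\times S^2$ is isotopic to a linear one. We do not know what happens there. Nor do we know whether a single closed 5-manifold can have a moduli space with infinitely many components.

## 2 The proof, granting one calculation

The proof has a 4-dimensional part and a geometric part. We begin with two consequences of the description by loops. Both are known; see [4, §2] and [10, 12]. Let
$$D_R=\{(0,s,x,0):x\leq 0\}\cap\mathcal B,\qquad D_S=\{(s,0,x,0):x\geq1\}\cap\mathcal B.$$
These are disjoint cocore disks, dual to $R$ and $S$.

**Lemma 3.** *In $H_2(\mathcal B)$ we have $\tau(D_S)-D_S=\pm R$ and $\tau(D_R)-D_R=\pm S$.*

*Proof.* In the complement of $c_R$, the cycle $\tau(D_S)-D_S$ is homologous to the surface swept out by $c_S$. That surface meets $D_R$ once, so the coefficient of $R$ is $\pm1$. The map $\tau$ preserves the relative self-intersection number of $D_S$, and the intersection form on $H_2(\mathcal B)$ vanishes. Hence the coefficient of $S$ is zero.

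We can gradually replace the translation of $c_S$ by the opposite translation of $c_R$. This is a homotopy of loops of disjoint framed arcs. So, up to isotopy, $\tau$ also comes from moving $c_R$, and the second formula follows in the same way. $\square$

**Lemma 4.** *If $\mathcal B$ is embedded in a closed 4-manifold $X$ and $S$ bounds an embedded 3-ball in $X$, then the twist along $\mathcal B$ is smoothly pseudoisotopic to the identity.*

*Proof.* Push $S$ just outside $\mathcal B$, across the part $S^2\times I$ of $\partial \mathcal B$ that bounds $\nu c_S$. Push a 3-ball bounded by the resulting sphere from $X\times\{1\}$ into $X\times[0,1]$, and remove its neighborhood $D^3\times D^2$. The upper boundary of what remains is the surgered manifold
$$X_S=(X\setminus S^2\times D^2)\cup (D^3\times S^1).$$
We recover $X\times[0,1]$ by attaching a 2-handle to $X_S$ along $c=\{0\}\times S^1$.

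A segment $D^3\times I$ of the neighborhood of $c$ fills $\nu c_S$ back in. Thus the isotopy of Definition 1 is an ambient isotopy $\psi_u$ of $X_S$ that moves $c$ through a loop of framed circles. Apply $(y,u)\mapsto(\psi_u(y),u)$ on a collar of $X_S$, with $u=1$ on $X_S$ itself. Since $\psi_1$ is the identity near $D^3\times S^1$, this map extends by the identity over the 2-handle and over the rest of the cobordism. The extension is the identity on the bottom and the twist on the top. $\square$

From now on $X=S^1\times S^3$. Choose disjoint embedded 3-balls $B_R,B_S\subset X$, with boundaries $R,S$. Join $R$ to $S$ by an arc $b_0$ that misses the interiors of the balls. The group $\pi_1(X\setminus(R\cup S))$, based at the midpoint of $b_0$, is free on a generator $t$ of $\pi_1(X)$ and meridians $x_R,x_S$.

For $n\geq1$, let $l$ be an embedded loop, meeting $b_0$ only at the basepoint, that reads the commutator
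$$[\,t\,x_R^{\,n}\,t^{-1},\ t^3x_S\,t^{-3}\,].$$
We take $l$ to cross the balls transversely, only at the $2n+2$ points that this word prescribes. Let
$$V\cong (S^2\times D^2)\,\natural\,(S^2\times D^2)\,\natural\,(S^1\times D^3)$$
be a thin regular neighborhood of $R\cup S\cup b_0\cup l$. Let $b_1\subset V$ be a second bar, which follows $b_0$ but detours once around $l$. The two bars give barbells in $V$ that agree near $R\cup S$. Call their twists $\tau_0$ and $\tau_1$, and put
$$f_n=\tau_1\tau_0^{-1}.$$
By Lemma 4, $f_n$ is smoothly pseudoisotopic to the identity. The calculation we postpone is the following.

**Proposition 5.** *The diffeomorphisms $f_n$, $n\geq1$, represent distinct elements of $\pi_0\mathrm{Homeo}(S^1\times S^3)$.*

Budney and Gabai found infinitely many barbell twists that are smoothly distinct in $S^1\times S^3$ [3], and infinitely many that are topologically distinct in $S^1\times D^3$ [4]. We need the closed manifold and the topological category together, so we give a direct proof in Section 3.

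We turn to the geometry. The following invariant is due to Farrell and Ontaneda [8, 9]. Let $\mathrm{Lin}$ be the group of maps $(z,u)\mapsto(\sigma(z),A(z)u)$ of $X$, with $\sigma\in\mathrm{Diff}(S^1)$ and $A\colon S^1\to O(4)$ smooth. It has eight components. Let $\mathcal D$ be the set of double cosets of its image in $\pi_0\mathrm{Homeo}(X)$. Each double coset is finite.

Let $(M,g_0)$ be a closed orientable hyperbolic 5-manifold, and let $\gamma$ be a primitive closed geodesic. Let $Q_\gamma=\mathbb H^5/\langle\gamma\rangle$ be the corresponding cover. Let $\partial Q_\gamma$ be the quotient by $\langle\gamma\rangle$ of $\partial\mathbb H^5$ minus the two endpoints of the axis.

Any $g\in\mathrm{Met}^{<0}(M)$ lifts to a metric on $Q_\gamma$ that is bi-Lipschitz to $g_0$ and has a unique primitive closed geodesic. The unit normal bundle of that geodesic can be identified with $X$, uniquely up to $\mathrm{Lin}$. In the universal cover, every point at infinity other than the ends of the axis is the endpoint of exactly one normal $g$-ray. Sending a normal vector to the endpoint of its ray therefore gives a homeomorphism $e_g\colon X\to\partial Q_\gamma$. Set
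$$I_\gamma(g)=[\,e_{g_0}^{-1}e_g\,]\in\mathcal D.$$

We use the following form of the Morse lemma [1, III.H.1 and III.H.3].

> $(*)$ Fix a compact set in $\mathbb H^5$ and a constant $C$. Suppose two $C$-bi-Lipschitz rays start in that set and stay within distance 1 of each other for a time $T$. Then the visual distance between their endpoints is bounded by a function of $T$ that tends to zero.

**Lemma 6.** *Fix $L>0$. The set*
$$\mathcal I(g)=\{I_\gamma(g):\gamma\text{ is a primitive closed $g_0$-geodesic of length }L\}$$
*defines a locally constant function on $\mathcal M^{<0}(M)$.*

*Proof.* Along a path $g_s$ in $\mathrm{Met}^{<0}(M)$, the closed geodesic of $Q_\gamma$ varies continuously, since it is unique and nondegenerate. We may identify its normal bundles with $X$ continuously. The normal rays are uniformly bi-Lipschitz, and they vary continuously on compact time intervals. By $(*)$, $e_{g_s}$ is an isotopy. Since $\mathrm{Met}^{<0}(M)$ is locally path connected, $\mathcal I$ is locally constant on it.

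Scaling does not change $I_\gamma$. Neither does a diffeomorphism homotopic to the identity, because its lift fixes $\partial\mathbb H^5$ and acts linearly on normal bundles. An isometry $\psi$ of $g_0$ permutes the geodesics of length $L$, and $I_{\psi\gamma}(\psi_*g)=I_\gamma(g)$. By Mostow rigidity, every diffeomorphism is a composite of maps of these two kinds. So $\mathcal I$ descends to the quotient. $\square$

The next lemma is the warping construction of Farrell and Jones [6], in the form used in [8]. Use polar coordinates $(x,r)\in X\times(0,\infty)$ about the core of $Q_\gamma$, and use them to identify $\partial Q_\gamma$ with $X$.

**Lemma 7.** *Let $f\in\mathrm{Diff}(X)$ be smoothly pseudoisotopic to the identity, and let $\epsilon>0$. For large $T$ there is a metric $g_f$ on $Q_\gamma$ with sectional curvatures within $\epsilon$ of $-1$, equal to $g_0$ outside $X\times[T,2T]$, such that the normal $g_f$-ray starting in direction $x$ ends at $f(x)$.*

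*Proof.* Write $g_0=dr^2+h_r$. Then $e^{-2r}h_r$ converges smoothly to a metric on $X$, and its $r$-derivatives tend to zero. Choose a smooth function $\chi\colon\mathbb R\to[0,1]$ that is $0$ near $(-\infty,1]$ and $1$ near $[2,\infty)$. Put
$$g'=dr^2+(1-\chi(r/T))\,h_r+\chi(r/T)\,f^*h_r .$$

On $X\times[T,2T]$ we have $g'=dr^2+e^{2r}k_r$. The metrics $k_r$ lie in a compact family independent of $T$, and their first two $r$-derivatives tend uniformly to zero as $T\to\infty$. Near a point $(x_0,r_0)$, dilate the coordinates of $X$ by $e^{r_0}$. In the new coordinates $g'$ becomes $C^2$-close to
$$dr^2+e^{2(r-r_0)}\cdot(\text{a flat metric}),$$
uniformly in $(x_0,r_0)$. That metric is hyperbolic, so the curvatures of $g'$ tend uniformly to $-1$.

The pseudoisotopy gives a diffeomorphism $\Psi$ of $Q_\gamma$ that is the identity for $r\leq T$ and is $f\times\mathrm{id}$ for $r\geq2T$. Take $g_f=\Psi_*g'$. The normal rays of $g'$ are the radial lines, so those of $g_f$ are the curves $r\mapsto\Psi(x,r)$. $\square$

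Wide tubes can always be found in covers. The argument is standard; compare [16] and [9].

**Lemma 8.** *Let $\gamma$ be a primitive closed geodesic in a closed hyperbolic manifold $M_0$, and let $\rho>0$. In some finite cover, $\gamma$ lifts to a closed geodesic of the same length with an embedded tube of radius $\rho$.*

*Proof.* In $\pi_1(M_0)$, the subgroup $\langle\gamma\rangle$ is both the stabilizer of the axis and the centralizer of $\gamma$. The elements outside it that move the axis to within distance $2\rho$ of itself form finitely many double cosets $\langle\gamma\rangle a_k\langle\gamma\rangle$. By residual finiteness there is a finite quotient in which no $a_k$ commutes with $\gamma$. Take the preimage of the cyclic subgroup generated by the image of $\gamma$. It contains $\gamma$ and misses all these double cosets. $\square$

*Proof of Theorem 2.* We may assume that $M_0$ is orientable and that $\epsilon<1$. Fix a primitive closed geodesic $\gamma$, of length $L$. Double cosets are finite, so Proposition 5 provides $f_{n_1},\dots,f_{n_N}$ whose classes in $\mathcal D$ are distinct and different from the class $1$ of the identity. Apply Lemma 7 to each of them, with a common $T$.

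Take $\rho>2T+L$, and let $M$ be the cover given by Lemma 8. Define $g_j$ to be the model metric for $f_{n_j}$ on the tube and $g_0$ elsewhere. It has the required curvatures. It is $C$-bi-Lipschitz to $g_0$, with $C$ independent of $\rho$.

The lift of $g_j$ to $Q_\gamma$ agrees with the model on $\{r<\rho\}$. By $(*)$, the map $e_{g_0}^{-1}e_{g_j}$ tends uniformly to $f_{n_j}$ as $\rho\to\infty$. The group $\mathrm{Homeo}(X)$ is locally contractible [5], so $I_\gamma(g_j)=[f_{n_j}]$ for large $\rho$.

Now let $\gamma'\neq\gamma$ be another primitive closed geodesic of length $L$ in $M$. It stays at distance at least $\rho-L$ from $\gamma$. Otherwise it would lie in the tube and lift to a second closed geodesic of $Q_\gamma$. Thus $g_j=g_0$ within distance $\rho-L-2T$ of $\gamma'$, and the preceding argument gives $I_{\gamma'}(g_j)=1$ for large $\rho$. One choice of $\rho$ works for all $\gamma'$ and all covers. Indeed, $\pi_1(M_0)$ has only finitely many conjugacy classes of translation length $L$, so only finitely many isometry types $Q_{\gamma'}$ occur.

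We conclude that $\mathcal I(g_j)\setminus\{1\}=\{[f_{n_j}]\}$, while $\mathcal I(g_0)=\{1\}$. Lemma 6 finishes the proof. $\square$

It remains to prove Proposition 5.

## 3 Calculating the triple linking numbers

We will define an isotopy invariant $\mu$ of homeomorphisms and show that $\mu(f_n)=\pm n$. It is a relative of the invariant $W_3$ of [3, 4] and of the theta graph invariants of Lescop [15] and Watanabe [17]. We set it up as a triple linking number so that no smoothness is needed. The method of computing with forms in a normal position comes from Kuperberg and Thurston [14] and Lescop [15]. Cohomology has real coefficients, and "near" means "on a neighborhood of".

**Definition 9.** Let $Z$ be a closed oriented topological manifold, and let $K_1,K_2,K_3\subset Z$ be disjoint compact sets. Let $u_i\in H^*(Z\setminus K_i)$ be classes whose degrees add up to $\dim Z$. Suppose that $u_i$ restricts to zero near $K_j$ for $j\neq i$, and represent it by a cocycle $w_i$ vanishing near those sets. The product $w_1w_2w_3$ vanishes near $K=K_1\cup K_2\cup K_3$. By excision it can be evaluated on $[Z]$. The result is the *triple linking number* $\langle u_1,u_2,u_3\rangle$.

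This does not depend on the cocycles. If $w_1$ changes by $dv$, the product changes by the coboundary of $vw_2w_3$, which also vanishes near $K$. The same holds in the other two slots. If $Z$ is smooth away from $K$, the number can be computed by integrating differential forms.

Identify the universal cover $\widetilde X$ with the nonzero quaternions, so that the deck transformation $t$ is multiplication by 2. Regard $\widetilde X$ as $S^4$ minus the poles $0$ and $\infty$. Put
$$P=(\widetilde X\times S^4)/t,$$
with the diagonal action. The map $(x,y)\mapsto([x],x^{-1}y)$ identifies $P$ with $X\times S^4$. For $k\in\mathbb Z\cup\{\pm\infty\}$ let $\delta_k=\{x^{-1}y=2^k\}$. For finite $k$ this is the set $\{y=t^kx\}$. Put
$$\Lambda_1=\{0,2\},\qquad\Lambda_2=\{1,\infty\},\qquad\Lambda_3=\{3,-\infty\},\qquad \kappa_i=\bigcup_{k\in\Lambda_i}\delta_k.$$
Then $P\setminus\kappa_i\simeq X\times S^3$. Let $u_i\in H^3(P\setminus\kappa_i)$ be pulled back from an integral generator of $H^3(S^3)$. It is characterized by its value on a meridian sphere of $\kappa_i$ and by its vanishing on $\kappa_j$ for $j\neq i$.

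Let $f$ be an orientation preserving homeomorphism of $X$ that acts trivially on $\pi_1$. A lift $\tilde f$ extends to $S^4$, fixing the poles. The homeomorphism $\phi=\tilde f\times\tilde f$ of $P$ does not depend on the lift. It preserves every $\delta_k$, and hence every $u_i$.

Let $Z$ and $K_i$ be the mapping tori of $\phi$ on $P$ and on $\kappa_i$. Since $H^2(X\times S^3)=0$, the Wang sequence shows that $u_i$ extends uniquely to a class $U_i\in H^3(Z\setminus K_i)$. Since $H^2(X)=0$, this class vanishes on $K_j$ for $j\neq i$. It then vanishes near $K_j$ as well, because $K_j$ is a compact manifold. Define
$$\mu(f)=\langle U_1,U_2,U_3\rangle .$$
A topological isotopy induces a homeomorphism of mapping tori preserving all of this data. So $\mu$ is an invariant of topological isotopy.

Now let $f=f_n$. The loop $l$ is null-homotopic in $X$, so $V$ lifts to $\widetilde X$. We fix a lift, use the same letters for it, and write $V_k=t^kV$. The translates of $B_R$ and $B_S$ are pairwise disjoint. The lifted loop $l$ meets only $tB_R$ and $t^3B_S$, and crosses them in the order $x_R^nx_Sx_R^{-n}x_S^{-1}$. In particular:
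$$\text{every translate of }l\text{ has linking number zero with every translate of }R\text{ or }S.\tag{1}$$

The number $\mu(f)$ will be a product of two factors. The first depends only on how $V$ is embedded.

**Lemma 10.** *Let $C_1,C_2,C_3\subset S^4$ be disjoint finite unions of translates of $V$ and poles. Let $t^ml\subset C_1$, $t^kz\subset C_2$ and $t^{k'}z'\subset C_3$, where $z,z'\in\{R,S\}$. The triple linking number of the Alexander duals of these cycles is $\pm n$ if*
$$\{t^kz,\ t^{k'}z'\}=\{t^{m+1}R,\ t^{m+3}S\},$$
*and is zero otherwise. The same holds if $V$ is enlarged by a thin collar.*

*Proof.* Let $\theta,\theta'$ be Thom forms of the balls $t^kB_z$ and $t^{k'}B_{z'}$, with disjoint supports. Let $O_j$ be a thin open collar neighborhood of $V_j$. By (1), $\theta=d\varphi$ on $O_j$ for each $V_j\subset C_1\cup C_3$. Let $\chi$ be a cutoff function supported in the sets $O_j$ and equal to 1 near the sets $V_j$. Then $\beta=\theta-d(\chi\varphi)$ represents the dual of $t^kz$ and vanishes near $C_1\cup C_3$. Define $\beta'=\theta'-d(\chi\varphi')$ in the same way. Again by (1), we can represent the dual of $t^ml$ by a 2-form $\beta_l$ that vanishes near the poles in $C_2\cup C_3$ and on $O_j$ for every $V_j\subset C_2\cup C_3$.

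Since $\theta\wedge\theta'=0$, the product $\beta_l\wedge\beta\wedge\beta'$ is supported in the sets $O_j$ with $V_j\subset C_1$. On these sets
$$\beta\wedge\beta'=d\xi,\qquad \xi=\chi\,(\varphi'\theta-\varphi\beta').$$
Near $V_j$, the form $\xi$ equals the closed form $\varphi'\,d\varphi$. By Alexander duality the triple linking number is
$$\pm\int_{t^ml}\varphi'\,d\varphi .$$
This vanishes unless both balls meet $t^ml$, which happens only in the stated case. In that case one of the two functions changes by $n$, then the other changes by $1$, and then they return in the same order. The integral is $\pm n$. The argument is unaffected by enlarging $V$. $\square$

The second factor depends only on the twists. Extend $D_R,D_S$ to cocore disks of $V$, and let $D_l$ be the cocore 3-ball dual to $l$. For $z\in\{l,R,S\}$ let $\alpha_z$ be a Thom form of $D_z$. We choose these three forms with disjoint supports. Together with $1$, they give a basis of $H^*(V)$.

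**Lemma 11.** *There are forms $\zeta_z$ supported in the interior of $V$ with $d\zeta_z=f^*\alpha_z-\alpha_z$. They satisfy*
$$\int_V f^*\alpha_l\wedge\zeta_R\wedge\alpha_S=\pm1.$$

*Proof.* The spine of $V$ can be pushed into $\partial V$. So $\tau_0$ and $\tau_1$ act trivially on $H_*(V)$. Their lifts fixing the boundary also act trivially on the homology of the infinite cyclic cover $\widehat V$. Since $\partial V$ is connected, $\zeta_l$ exists.

By Lemma 3, $\tau_0$ and $\tau_1$ change each of $D_R,D_S$ by the same element of $H_2(V)$. Thus $f(D_R)-D_R$ and $f(D_S)-D_S$ are null-homologous. These two disks form a basis of $H_2(V,\partial V)$, so $\zeta_R$ and $\zeta_S$ exist.

Applying Lemma 3 to the lifted barbells gives more. For a lift $\widehat D_S$ of $D_S$,
$$f(\widehat D_S)-\widehat D_S=\pm(\widehat R_1-\widehat R_0)\in H_2(\widehat V),\tag{2}$$
where $\widehat R_j$ is the lift of $R$ reached along the bar $b_j$. These two lifts lie in adjacent sheets.

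The 2-form $f^*\alpha_l\wedge\zeta_R$ vanishes near $\partial V$. It is closed near the support of $\alpha_S$, since $f^*\alpha_l\wedge f^*\alpha_R=0$ and $\alpha_R$ vanishes there. On $D_S$ we have $f^*\alpha_l=d\zeta_l$ and $d\zeta_R=f^*\alpha_R$. Therefore
$$\int_V f^*\alpha_l\wedge\zeta_R\wedge\alpha_S=\pm\int_{D_S}d\zeta_l\wedge\zeta_R=\mp\int_{D_S}\zeta_l\,f^*\alpha_R .$$

On $\widehat V$ write $\alpha_l=d\psi$, with $\psi=0$ on $\widehat D_S$. Then $\zeta_l=\psi\circ f$ on $\widehat D_S$. On the support of each lift of $\alpha_R$, the function $\psi$ is a constant integer, which numbers the sheet. So the last integral counts the intersections of $f(\widehat D_S)$ with the lifts of $D_R$, weighted by sheet number. By (2) this count is $\pm1$. $\square$

To combine the two factors, we put forms representing the classes $u_i$ in a normal position. Let $V'$ be $V$ enlarged by a thin collar, and extend the forms $\alpha_z$ over it. For $k\in\mathbb Z$ define the *block*
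$$E_k=V'\times V'_k\subset P.$$
The blocks are disjoint, and $E_k$ meets $\delta_j$ only for $j=k$. Put
$$A_i=V\times\Bigl(\widetilde X\setminus\bigcup_{m\in\Lambda_i\cap\mathbb Z}\operatorname{int}V'_m\Bigr),\qquad B_i=\Bigl(\widetilde X\setminus\bigcup_{m\in\Lambda_i\cap\mathbb Z}\operatorname{int}V'_{-m}\Bigr)\times V.$$
These embed in $P\setminus\kappa_i$. They meet each other, and meet the sections $\delta_k$ with $k$ finite, only in the interiors of blocks $E_k$ with $k\notin\Lambda_i$. For $z\in\{l,R,S\}$ put
$$z^{(1)}=z-t^2z,\qquad z^{(2)}=tz,\qquad z^{(3)}=t^3z .$$

**Lemma 12.** *The class $u_i$ is represented by a closed form $\omega_i$ with the following properties.*

1. *It vanishes near $\kappa_j$ for $j\neq i$, and near $E_k$ for $k\notin\Lambda_i$.*
2. *Near $A_i$,*
$$\omega_i=\beta_{i,0}(y)+\sum_{z\in\{l,R,S\}}\alpha_z(x)\wedge\beta_{i,z}(y).$$
*Here the forms $\beta$ are closed. They vanish near $V'_k$ for $k\notin\Lambda_i$, and near each pole whose label is not in $\Lambda_i$. The form $\beta_{i,z}$ is Alexander dual to $\pm z^{(i)}$.*
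3. *Near $B_i$ the same holds, with $x$ and $y$ exchanged and $t$ replaced by $t^{-1}$.*

*Proof.* Let $z$ be one of $l,R,S$, and let $z'$ be a cycle of dimension $3-\dim z$ in the complement of the $V_m$ with $m\in\Lambda_i$. Then $z'$ bounds a chain in $\widetilde X$. Intersecting the product of $z$ and this chain with $\kappa_i$ gives
$$u_i(z\times z')=\pm\operatorname{lk}(z^{(i)},z').\tag{3}$$

Start with a representative that vanishes near $\kappa_j$ for $j\neq i$. Let $k\notin\Lambda_i$. The group $H_3(E_k)$ is spanned by products of a circle and a sphere. By (1) and (3), the form is exact near $E_k$. If $k\in\Lambda_j$, the primitive can be chosen to vanish near $\delta_k$, because restriction to the diagonal $H^2(V\times V)\to H^2(V)$ is onto.

Cut off each primitive and subtract its differential. Do this only at blocks near which the form is not already zero. These changes are locally finite away from $\delta_{\pm\infty}$. They preserve the vanishing near $\delta_{\pm\infty}$ where it is required. This gives property 1.

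Now apply the Künneth theorem to a product neighborhood of $A_i$. We work relative to the set of $y$ lying in some $V'_k$ with $k\notin\Lambda_i$, or close to a pole whose label is not in $\Lambda_i$. The theorem writes the form as the expression in property 2 plus $d\xi$, where $\xi$ and the forms $\beta$ vanish near that set. Cut off $\xi$ close to $A_i$ and subtract its differential. This preserves property 1, and (3) identifies the classes of the forms $\beta_{i,z}$.

Finally do the same near $B_i$. The two corrections do not interfere, because small neighborhoods of $A_i$ and $B_i$ overlap only in blocks where both corrections vanish. $\square$

*Proof of Proposition 5.* We first construct a 2-form $\eta_i$ on $P\setminus\kappa_i$ with $d\eta_i=\phi^*\omega_i-\omega_i$. Near $A_i$ the forms $\beta$ are invariant under $\tilde f$, since they vanish wherever $\tilde f$ moves the point $y$. There we take
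$$\eta_i=\sum_z\zeta_z(x)\wedge\beta_{i,z}(y).$$
We use the corresponding formula near $B_i$. Both formulas give zero on the overlap. Outside $A_i$, $B_i$ and the blocks $E_m$ with $m\in\Lambda_i$, the difference $\phi^*\omega_i-\omega_i$ vanishes, and we put $\eta_i=0$.

The obstruction to extending $\eta_i$ over $E_m\setminus\delta_m$ lies in $H^3(E_m\setminus\delta_m,\ \partial E_m\setminus\delta_m)$. By the Thom isomorphism for the diagonal, this group sits in an exact sequence between
$$H^3(E_m,\partial E_m)\cong H_5(V\times V)=0\qquad\text{and}\qquad H^0(V',\partial V')=0 .$$
So the extension exists. The resulting form $\eta_i$ vanishes near $\kappa_j$ for $j\neq i$, and on $E_k$ for $k\notin\Lambda_i$.

Choose functions $\chi_1,\chi_2,\chi_3$ on $[0,1]$ that rise from 0 to 1 in three disjoint interior intervals, in that order. Write $Z=P\times[0,1]/(p,1)\sim(\phi(p),0)$, with $s$ the coordinate on $[0,1]$. The forms
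$$\Omega_i=\omega_i+d(\chi_i(s)\,\eta_i)$$
descend to $Z\setminus K_i$. They represent the classes $U_i$, and they vanish near $K_j$ for $j\neq i$. Hence
$$\mu(f)=\int\Omega_1\wedge\Omega_2\wedge\Omega_3 .$$

On each block at least two of the three factors vanish. Away from the blocks, and where neither $x$ nor $y$ lies in a translate of $V$, the integrand has no $ds$ component and so is zero. Two regions remain.

In the first region, $x\in V$ and $y$ lies outside all the sets $V'_k$. There
$$\Omega_i=\beta_{i,0}+\sum_z\hat\alpha_{i,z}\wedge\beta_{i,z},\qquad \hat\alpha_{i,z}=\alpha_z+d(\chi_i\zeta_z).$$
The contribution of this region is therefore
$$\sum_{z_1,z_2,z_3}\pm\int_{V\times[0,1]}\hat\alpha_{1,z_1}\wedge\hat\alpha_{2,z_2}\wedge\hat\alpha_{3,z_3}\ \cdot\ \int\beta_{1,z_1}\wedge\beta_{2,z_2}\wedge\beta_{3,z_3}.$$
The first integrand must have degree five. This excludes the terms containing some $\beta_{i,0}$, and it forces exactly one of the $z_i$ to be $l$.

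The second integral is the triple linking number of $z_1^{(1)},z_2^{(2)},z_3^{(3)}$. By Lemma 10, a nonzero term requires one label from each of $\{0,2\}$, $\{1\}$ and $\{3\}$, together forming a set $\{m,m+1,m+3\}$. The only possibility is $\{0,1,3\}$, with $(z_1,z_2,z_3)=(l,R,S)$. For that term the second integral is $\pm n$.

Compute the first integral of that term one interval at a time. The interval on which $\chi_1$ rises contributes zero, because $\alpha_R\wedge\alpha_S=0$. The interval on which $\chi_3$ rises contributes zero, because $f^*(\alpha_l\wedge\alpha_R)=0$. The middle interval contributes
$$\pm\int_Vf^*\alpha_l\wedge\zeta_R\wedge\alpha_S=\pm1,$$
by Lemma 11. So the first region contributes $\pm n$.

In the second region, $y\in V$ and $x$ lies outside all the sets $V'_k$. The same expansion applies with the labels negated. The possible sets of labels are now $\{-3,-1,0\}$ and $\{-3,-2,-1\}$. Neither has the form $\{m,m+1,m+3\}$, so this region contributes zero.

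Thus $\mu(f_n)=\pm n$, and no two of the maps $f_n$ are topologically isotopic. $\square$

## References

[1] M. R. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[2] K. Burns and A. Katok, *Manifolds with non-positive curvature*, Ergodic Theory Dynam. Systems 5 (1985), 307–317.

[3] R. Budney and D. Gabai, *Knotted 3-balls in $S^4$*, arXiv:1912.09029.

[4] R. Budney and D. Gabai, *On the automorphism groups of hyperbolic manifolds*, Int. Math. Res. Not. 2025, no. 7, rnaf083.

[5] R. D. Edwards and R. C. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971), 63–88.

[6] F. T. Farrell and L. E. Jones, *Negatively curved manifolds with exotic smooth structures*, J. Amer. Math. Soc. 2 (1989), 899–908.

[7] F. T. Farrell and P. Ontaneda, *On the topology of the space of negatively curved metrics*, J. Differential Geom. 86 (2010), 273–301.

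[8] F. T. Farrell and P. Ontaneda, *Teichmüller spaces and bundles with negatively curved fibers*, arXiv:0709.0998.

[9] F. T. Farrell and P. Ontaneda, *The moduli space of negatively curved metrics of a hyperbolic manifold*, arXiv:0805.2635.

[10] D. T. Gay, *Diffeomorphisms of the 4-sphere, Cerf theory and Montesinos twins*, Algebr. Geom. Topol. 25 (2025), 2817–2849.

[11] D. T. Gay, *On Watanabe's theta graph diffeomorphism in the 4-sphere*, Pacific J. Math. 340 (2026), no. 2.

[12] D. T. Gay and D. Hartman, *Relations amongst twists along Montesinos twins in the 4-sphere*, arXiv:2206.02265.

[13] D. Kosanović, *Diffeomorphisms of 4-manifolds from graspers*, Proc. Lond. Math. Soc. 131 (2025), e70065.

[14] G. Kuperberg and D. Thurston, *Perturbative 3-manifold invariants by cut-and-paste topology*, arXiv:math/9912167.

[15] C. Lescop, *On the cube of the equivariant linking pairing for knots and 3-manifolds of rank one*, arXiv:1008.5026.

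[16] D. D. Long, *Immersions and embeddings of totally geodesic surfaces*, Bull. London Math. Soc. 19 (1987), 481–484.

[17] T. Watanabe, *Theta-graph and diffeomorphisms of some 4-manifolds*, arXiv:2005.09545.
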